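\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\sM}{\mathsf M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\He}{Hess}
\DeclareMathOperator{\tr}{tr}

\title{Triviality of lattice field theories with convex interaction\\
in dimension $d\geq 3$}
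\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in dimension $d\geq 3$ the continuum limits of translation invariant lattice fields with a convex self-interaction are Gaussian, for any number of components and for any dependence of the potential and of the field normalisation on the cutoff.
In the canonical normalisation the limits are free fields with a mass matrix.
The proof rests on a bound for third cumulants which is uniform over all convex potentials, obtained by stochastic localisation and the Brascamp--Lieb inequality.
\end{abstract}

\section{Introduction}
\subsection{Model and main results}

This paper is about the continuum limits of $n$-component lattice fields with a convex self-interaction in dimension $d\geq 3$.
We call $V\colon \R^n\to(-\infty,\infty]$ admissible if it is convex, lower semicontinuous and finite on a non-empty open set.
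Given a finite set $\Lambda\subset\Z^d$ and admissible potentials $(V_x)_{x\in\Lambda}$, the model is the probability measure on $(\R^n)^\Lambda$ given by
\begin{equation}
\label{eq:model}
\mu(d\phi)\propto \exp\Big[-\frac12\ip{\phi}{Q\phi}-\sum_{x\in\Lambda}V_x(\phi_x)\Big]d\phi,
\qquad
(Q\phi)_x=\frac{1}{4d}\sum_{y\sim x}(\phi_x-\phi_y),
\end{equation}
where $\phi$ is extended by zero outside $\Lambda$.
The factor $1/4d$ is a convenient choice of units for $\phi$.
Other boundary values only add linear terms to the $V_x$, and are therefore included.

Examples are the exponential interaction $\lambda e^{\beta\phi}$, the sinh-Gordon interaction $\lambda\cosh(\beta\phi)$, the Toda interactions $\sum_i\lambda_ie^{\beta_i\cdot\phi}$ and the series $\sum_k\lambda_k|\phi|^{2k}$, all with non-negative couplings.
To each of them one may add a mass term, an external field and the constraint that $\phi_x$ lies in a convex set.
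No symmetry, smoothness or growth condition is imposed.

A \emph{convex state} is a probability measure on $(\R^n)^{\Z^d}$ which is a weak limit of measures \eqref{eq:model} as $\Lambda\uparrow\Z^d$, where the potentials may vary along the sequence.
Every extremal Gibbs measure of an admissible potential is a convex state.
So is \eqref{eq:model} itself, as one sees by placing a diverging mass term outside $\Lambda$.

The triviality problem asks whether the potential and the normalisation of the field can be tuned with the lattice spacing in such a way that a non-Gaussian field appears in the limit.
Since the potential is an arbitrary convex function, there are infinitely many parameters to tune, and we need estimates that do not depend on it at all.
Our first result is such an estimate.
It says that a linear statistic is close to Gaussian as soon as none of its summands is comparable to the sum, just as for independent log-concave random variables.
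We write $\cW_1$ for the Wasserstein distance.

\begin{theorem}
\label{thm:clt}
Let $d\geq3$. There is a constant $c_d$, depending only on $d$, such that the following holds for every $n\geq 1$, every convex state and every finitely supported $f\colon\Z^d\to\R^n$.
Set $X=\sum_xf_x\cdot\phi_x$, $\sigma^2=\var X$, $\sigma_x^2=\var(f_x\cdot\phi_x)$ and $\sigma_*=\max_x\sigma_x$. Then
\begin{align}
\label{eq:variance-lower}
\sum_x\sigma_x^2&\leq c_d\,\sigma^2,\\
\label{eq:wasserstein}
\cW_1\big(X-\E X,\ \cN(0,\sigma^2)\big)&\leq c_d\,\sigma^{41/42}\sigma_*^{1/42}.
\end{align}
\end{theorem}

Now let the lattice spacing $\epsilon$ tend to $0$ along a sequence.
For each $\epsilon$ choose a convex state $\mu_\epsilon$, a matrix $T_\epsilon\in\R^{n\times n}$ and a function $b_\epsilon\colon\Z^d\to\R^n$.
The renormalised field is
\begin{equation}
\label{eq:field}
\Phi_\epsilon(F)=\sum_{x\in\Z^d}F(\epsilon x)\cdot T_\epsilon\big(\phi_x-b_\epsilon(x)\big),
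\qquad \phi\sim\mu_\epsilon,\quad F\in C_c^\infty(\R^d,\R^n).
\end{equation}
A continuum limit is a limit of $\Phi_\epsilon$ in the sense of finite dimensional distributions.

\begin{corollary}
\label{cor:triviality}
Let $d\geq3$. Assume that the states $\mu_\epsilon$ are translation invariant, or else that $T_\epsilon\to0$.
Then every continuum limit is Gaussian.
\end{corollary}

The canonical normalisation is $T_\epsilon=(4d)^{-1/2}\epsilon^{(d+2)/2}$ and $b_\epsilon(x)=\E\phi_x$.
In this case we obtain a better rate and we determine the possible limits.

\begin{theorem}
\label{thm:free}
Let $d\geq3$ and let $\Phi_\epsilon$ be canonically normalised.
\begin{itemize}
\item[(i)] For every $F$ there is $c_F$, depending only on $F$ and $d$, such that for $\epsilon\leq1/2$ and $\tau\in\R$
\begin{equation}
\label{eq:rate}
\Big|\log\E\big[e^{\tau\Phi_\epsilon(F)}\big]-\frac{\tau^2}{2}\var\Phi_\epsilon(F)\Big|
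\leq c_F|\tau|^3\,\epsilon^{(d-2)/2}\sqrt{\log(1/\epsilon)}.
\end{equation}
\item[(ii)] Let the states $\mu_\epsilon$ be translation invariant.
Then every subsequence has a further subsequence along which $\Phi_\epsilon$ converges to the centred Gaussian field with covariance
\begin{equation}
\label{eq:free-covariance}
(-\Delta+\sM)^{-1}\Pi,
\end{equation}
where $\Pi$ is the orthogonal projection onto a subspace $E\subseteq\R^n$ and $\sM$ is a symmetric non-negative linear map on $E$.
\end{itemize}
\end{theorem}

\begin{remark}
The components in $E^\perp$ are those of infinite mass.
Every pair $(E,\sM)$ arises from quadratic potentials.
Thus the only trace that a convex interaction leaves on the canonical limit is a mass term.
\end{remark}

\begin{remark}
None of the hypotheses of Corollary \ref{cor:triviality} can be dropped.
In $d=2$ the exponential and the sinh-Gordon interactions have non-Gaussian limits \cite{HK71,Hof25}.
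In $d=3$ the $\phi^4_3$ field is a non-Gaussian canonical limit \cite{BFS83}, and its lattice potential fails to be convex only because of the mass counterterm.
Without translation invariance and with $T_\epsilon=1$ one could freeze all spins but one.
We have not tried to optimise the exponent $1/42$.
\end{remark}

\begin{remark}
Translation invariant convex states are easy to obtain.
If $V_x=V$ contains a positive mass term, however small, then \eqref{eq:model} converges to such a state as $\Lambda\uparrow\Z^d$, by Dobrushin's contraction argument.
The class is closed under weak limits, so it also contains every limit in which the mass term is removed afterwards.
\end{remark}

\subsection{Literature}

Triviality of the $\phi^4$ model was proved by Aizenman \cite{Aiz82} and Fr\"ohlich \cite{Fro82} for $d>4$, and by Aizenman and Duminil-Copin \cite{ADC21} for $d=4$.
Panis \cite{Pan23} extended these results to long range interactions.
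These works use correlation inequalities for special classes of even single-site measures with one or two components.
They cover the critical point of a double well, which is outside our setting.
On the other hand, they apply neither to nearest neighbour models in $d=3$ nor to general convex potentials on $\R^n$.

Non-polynomial interactions have repeatedly been proposed as a way around triviality.
The exponential interaction was constructed in $d=2$ by H\o egh-Krohn \cite{HK71}.
Albeverio, Gallavotti and H\o egh-Krohn \cite{AGH79} proved that for $d>2$ the Wick ordered interaction $\lambda:\!e^{\beta\phi}\!:$ gives the free field when the cutoff is removed.
This is the earlier result closest to ours.
It concerns one interaction and one renormalisation prescription, and as far as we know it has remained open whether another prescription, or another convex potential, could give an interacting limit.
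Halpern and Huang \cite{HH96} argued from the linearised renormalisation group that certain potentials growing like $e^{c|\phi|^2}$ define non-trivial asymptotically free theories in $d>2$; this was disputed by Morris \cite{Mor96}.
Their potentials \cite[(56)]{HH96} with $r>0$ and $a>0$ are series in $|\phi|^2$ with positive coefficients, so Corollary \ref{cor:triviality} excludes an interacting limit of the corresponding lattice models.
Their symmetry breaking potentials are not convex and are not covered.
Bounded interactions were studied by Dybalski \cite{Dyb25}.

Central limit theorems for a fixed Gibbs measure were proved by Newman \cite{New80} under the FKG inequality and by Naddaf and Spencer \cite{NS97} for uniformly convex gradient interactions; see \cite{BCS26} for recent results on non-convex gradient interactions.
Conlon and Spencer \cite{CS14} obtained a strong central limit theorem for gradient models by bounding third cumulants under all exponential tilts, and we deduce Theorem \ref{thm:free}(i) from a cumulant bound in the same way.
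Their bound involves $\|V'''\|_\infty$, which is not available when the potential changes with the cutoff.

Our framework is Eldan's stochastic localisation \cite{Eld13}, which is equivalent to the Polchinski flow; see \cite{BBD24}.
Decompositions that end in a product measure were used for functional inequalities in \cite{BB19,CE22}.
The linearised flow appears in \cite{MS24}, and the use of the quadratic variation for normal approximation in \cite{EMZ20}.
The first bound in Proposition \ref{prop:domination} is a counterpart of the correlation bounds of Helffer and Sj\"ostrand \cite{HS94}.
Convexity of the renormalised potential is combined with the Brascamp--Lieb inequality by Hofstetter \cite{Hof25} for the sinh-Gordon model in $d=2$, and we use the same combination in Lemma \ref{lem:harnack}.
Lemma \ref{lem:bochner} uses the Bochner formula in the manner of \cite{BK20,Kla23}, and is related to the stability of the Bakry--\'Emery theorem \cite{CF20}.
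The main new estimate is Proposition \ref{prop:cumulant}.

\subsection{Notation}

We write $\lesssim$ for an inequality up to a constant depending only on $d$, and indicate any further dependence by a subscript.
For $v\in\R^n$ and a matrix $C\geq 0$ we set $|v|_C^2=v\cdot Cv$.
For $f,g\in(\R^n)^\Lambda$ we put $\ip fg=\sum_xf_x\cdot g_x$, we write $|f|$ for the function $x\mapsto|f_x|$, and $\|f\|_q$ for its $\ell^q$ norm.
Norms of random variables are denoted by $\|\cdot\|_{L^p}$.
Symmetric matrices are identified with bilinear forms, and scalar kernels act on each component separately.

We use the following standard facts on log-concave measures.
\begin{itemize}
\item Marginals of log-concave functions are log-concave (Pr\'ekopa's theorem, see \cite{BL76}).
\item For a density $e^{-H}$ with $\He H>0$ we have the Brascamp--Lieb inequality $\var g\leq\E[\nabla g\cdot(\He H)^{-1}\nabla g]$ \cite{BL76}.
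If $\He H\geq1$, then $\|g-\E g\|_{L^p}\lesssim\sqrt p$ for $1$-Lipschitz $g$ and $p\geq 1$ \cite{BGL14}.
By approximation, a measure with log-concave density relative to a Gaussian of covariance $G$ has covariance at most $G$, and its centred linear statistics $\ip f\phi-\E\ip f\phi$ are sub-Gaussian on the scale $\ip f{Gf}^{1/2}$.
\item A real log-concave random variable $\xi$ of variance $\sigma^2>0$ satisfies $\|\xi-\E\xi\|_{L^4}\lesssim\sigma$, and its density is at most $1/\sigma$ \cite{LV07}.
\item Log-concave measures with identity covariance in dimension at most $3$ satisfy the Poincar\'e inequality with an absolute constant \cite{KLS95}.
\end{itemize}
By the second fact, all moments and exponential moments of finitely supported linear statistics converge along a sequence defining a convex state.
It is therefore enough to prove Theorem \ref{thm:clt} and Theorem \ref{thm:free}(i) for the measures \eqref{eq:model}.

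\section{Stochastic localisation}
\label{sec:localisation}

In this section we connect $\mu$ to a product measure by a random flow, and we state the three estimates from which the main results follow.
The set $\Lambda$ and the potentials are fixed.

\subsection{The flow and its linearisation}

Let $P=1-Q$. This is the transition matrix of the lazy simple random walk killed outside $\Lambda$.
It has non-negative entries, and $0\leq P<1$ as a quadratic form. For $t\in[0,1]$ set
\begin{equation}
G_t=(Q+tP)^{-1}=\sum_{j\geq0}(1-t)^jP^j,\qquad G=G_0.
\end{equation}
Since $d\geq3$, we have uniformly in $\Lambda$ the heat kernel, Green function and Sobolev bounds \cite{Woe00}
\begin{equation}
\label{eq:lattice}
P^j(x,y)\lesssim(1+j)^{-d/2},\qquad G(x,y)\lesssim(1+|x-y|)^{2-d},\qquad \|f\|_{2d/(d-2)}^2\lesssim\ip f{Qf}.
\end{equation}
The first one gives $\|P^j\|_{2\to\infty}\lesssim(1+j)^{-d/4}$, and by interpolation $\|P^j\|_{2\to12}\lesssim(1+j)^{-5d/24}\leq(1+j)^{-5/8}$. Summing over $j$, we find
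\begin{equation}
\label{eq:resolvent}
\|G_t\|_{2\to12}\lesssim t^{-3/8},\qquad \|G_t\|_{q\to q}\leq t^{-1}\quad(1\leq q\leq\infty).
\end{equation}

For $t\in[0,1]$ and $h\in(\R^n)^\Lambda$ define the probability measure
\begin{equation}
\mu_{t,h}(d\phi)\propto\exp\Big[\ip h\phi-\frac t2\ip\phi{P\phi}\Big]\mu(d\phi).
\end{equation}
We denote its mean, covariance and third cumulant tensor by $m_t(h)$, $A_t(h)=\nabla m_t(h)$ and $K_t(h)=\nabla A_t(h)$.
By the Brascamp--Lieb inequality,
\begin{equation}
\label{eq:BL}
0\leq A_t(h)\leq G_t\leq G.
\end{equation}
For fixed $\Lambda$, the tensor $K_t(h)$ is thus also bounded uniformly in $t$ and $h$, by log-concavity.
Let $W$ be a standard Brownian motion in $(\R^n)^\Lambda$ with filtration $(\cF_t)$.
By \eqref{eq:BL} the equation
\begin{equation}
dh_t=Pm_t(h_t)\,dt+P^{1/2}dW_t,\qquad h_0=0,
\end{equation}
has a Lipschitz drift and hence a unique strong solution.
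From now on $m_t$, $A_t$ and $K_t$ are evaluated at $h_t$, and $\mu_t=\mu_{t,h_t}$.

Because $Q+P=1$, the measure $\mu_1$ is the product of the single-site measures
\begin{equation}
\label{eq:single-site}
\nu_x(d\xi)\propto\exp\big[-\tfrac12|\xi|^2-V_x(\xi)+h_1(x)\cdot\xi\big]d\xi .
\end{equation}
Let $C_x$ be the covariance and $\kappa_x$ the third cumulant tensor of $\nu_x$.
Then $0\leq C_x\leq1$, and $C:=A_1$ and $K_1$ are the direct sums of the $C_x$ and of the $\kappa_x$.

For $s\in[0,1]$ and deterministic $f\in(\R^n)^\Lambda$, the linearised flow $Y=Y^{s,f}$ is the solution of
\begin{equation}
\label{eq:linearised}
\partial_tY_t=PA_tY_t,\quad t\in[s,1],\qquad Y_s=f.
\end{equation}
It is adapted and bounded. We also set $Z_t=A_tY_t$.

\begin{lemma}
\label{lem:martingales}
We have $\E\mu_t=\mu$ for all $t$, and
\begin{equation}
\label{eq:dm-dA}
dm_t=A_tP^{1/2}dW_t,\qquad dA_t=-A_tPA_t\,dt+K_t(P^{1/2}dW_t,\cdot,\cdot).
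\end{equation}
If $Y,Y',Y''$ are linearised flows started no later than $s$, then $Z_t=A_tY_t$ and $K_t(Y_t,Y_t',Y_t'')$ are bounded martingales on $[s,1]$, and
\begin{equation}
\label{eq:dZ}
dZ_t=K_t(P^{1/2}dW_t,Y_t,\cdot).
\end{equation}
\end{lemma}

\begin{proof}
For $g$ of polynomial growth, the function $I_g(t,h)=\int ge^{\ip h\phi-t\ip\phi{P\phi}/2}d\mu$ solves $\partial_tI_g+\frac12\tr(P\He I_g)=0$.
Hence $\mu_{t,h}(g)=I_g/I_1$ is annihilated by
\[
\cL=\partial_t+\ip{Pm_t(h)}{\nabla}+\tfrac12\tr(P\He),
\]
which is the generator of $(t,h_t)$.
For bounded $g$ it follows that $\mu_t(g)$ is a martingale, so $\E\mu_t=\mu$.
For $g(\phi)=\phi$ we get $\cL m=0$. Differentiating this once and twice in $h$ gives $\cL A=-APA$ and
\[
(\cL K)(y,y',y'')=-K(PAy,y',y'')-K(y,PAy',y'')-K(y,y',PAy'').
\]
It\^o's formula now gives \eqref{eq:dm-dA}.
In $A_tY_t$ and in $K_t(Y_t,Y_t',Y_t'')$ these drifts cancel against \eqref{eq:linearised}, and both processes are bounded.
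\end{proof}

\subsection{Estimates for the linearised flow}

The first estimate says that the linearised flow is dominated by that of the free field.

\begin{proposition}
\label{prop:domination}
Let $Y=Y^{s,f}$. Then $|Y_1|\leq G_s|f|$ a.s. Moreover, for $p\in[1,\infty)$,
\begin{equation}
\label{eq:domination-p}
\big\|\,|Y_1(x)|_{C_x}\big\|_{L^p}\leq\sum_yG_s(x,y)\,\big\|\,|f_y|_{C_y}\big\|_{L^p}.
\end{equation}
\end{proposition}

The other two estimates involve the random non-negative quadratic form
\begin{equation}
\label{eq:energy}
\cE(y)=\ip y{Cy}-\ip{Cy}{PCy}=\sum_xy_x\cdot C_x(1-C_x)y_x+\ip{Cy}{QCy},
\end{equation}
which we call the energy.

\begin{proposition}
\label{prop:energy}
We have $\E[\cE(Y_1^{s,f})\mid\cF_s]\leq A_s(f,f)$.
\end{proposition}

\begin{proposition}
\label{prop:cumulant}
For all $q\in[1,\infty)$, all $y,y',y''\in(\R^n)^\Lambda$ and every value of $h_1$,
\begin{equation}
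\label{eq:cumulant}
|K_1(y,y',y'')|\lesssim\sqrt q\,\|y\|_q\,\cE(y')^{1/2}\cE(y'')^{1/2}.
\end{equation}
\end{proposition}

These statements are proved in Sections \ref{sec:flow} and \ref{sec:cumulant}.
We apply \eqref{eq:cumulant} to the terminal value of the martingale $K_t(Y_t^{s,g},Y_t^{s,f},Y_t^{s,f})$ and insert the other two propositions.
This gives, for all $s\in[0,1]$ and $q\in[1,\infty)$,
\begin{equation}
\label{eq:key}
|K_s(g,f,f)|\lesssim\sqrt q\,\big\|G_s|g|\big\|_q\,A_s(f,f)\qquad\text{a.s.}
\end{equation}
At $s=0$, this bounds a third cumulant of $\mu$ by a variance, with a constant in which the potentials do not appear.

\section{Domination and energy: proofs of Proposition \ref{prop:domination} and Proposition \ref{prop:energy}}
\label{sec:flow}

Both results follow from the martingale property of $Z$.
The first uses that $P$ has non-negative entries, and the second that it is non-negative as a form.

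\begin{proof}[Proof of Proposition \ref{prop:domination}]
By \eqref{eq:linearised} and Lemma \ref{lem:martingales},
\begin{equation}
\label{eq:Y-integral}
Y_1=f+P\int_s^1Z_t\,dt,\qquad Z_t=\E[CY_1\mid\cF_t].
\end{equation}
Let $\alpha_x$ be the left hand side of \eqref{eq:domination-p} and let $\gamma_x=\|\,|f_x|_{C_x}\|_{L^p}$.
Since $|C_xv|\leq|v|_{C_x}\leq|v|$, and since conditional expectation contracts $L^p$, we obtain the pointwise inequality $\alpha\leq\gamma+(1-s)P\alpha$.
The matrix $G_s=(1-(1-s)P)^{-1}$ has non-negative entries, so $\alpha\leq G_s\gamma$.
The same argument with $\alpha_x=\|Y_1(x)\|_{L^\infty}$ and $\gamma=|f|$ gives the first claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
The process $\ip{Y_t}{Z_t}-\int_s^t\ip{Z_r}{PZ_r}dr$ is a bounded martingale which starts at $A_s(f,f)$.
Since $P\geq0$, the process $\ip{Z_t}{PZ_t}$ is a non-negative submartingale. Therefore
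\[
A_s(f,f)=\E\Big[\ip{Y_1}{Z_1}-\int_s^1\ip{Z_t}{PZ_t}dt\Bigm|\cF_s\Big]
\geq\E\big[\ip{Y_1}{Z_1}-\ip{Z_1}{PZ_1}\bigm|\cF_s\big].
\]
As $Z_1=CY_1$, the last integrand is $\cE(Y_1)$.
\end{proof}

\section{Third cumulants: proof of Proposition \ref{prop:cumulant}}
\label{sec:cumulant}

We first estimate the third cumulant of a single site, and then sum over the sites with the Sobolev inequality.

\subsection{One site}

Let $V$ be admissible, and let $\xi\in\R^n$ have density proportional to $e^{-|\xi|^2/2-V(\xi)}$.
The measures \eqref{eq:single-site} are of this form.
In this subsection $C$ and $\kappa$ denote the covariance and the third cumulant tensor of $\xi$, and $D=1-C\geq0$.
By H\"older's inequality and log-concavity,
\begin{equation}
\label{eq:trivial}
|\kappa(u,v,w)|\lesssim|u|_C|v|_C|w|_C.
\end{equation}
This is a good bound in the directions in which $\xi$ is almost frozen.
The next two lemmas deal with the directions $z$ in which $|z|_D$ is small, that is, in which $\xi$ is almost free.

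\begin{lemma}
\label{lem:harnack}
For $\theta\in(0,1]$ and $u,z\in\R^n$,
\begin{equation}
|\kappa(u,z,z)|\lesssim\theta^{-1/2}|u|\,|z|_D^{2-2\theta}|z|^{2\theta}.
\end{equation}
\end{lemma}

\begin{proof}
We may take $|u|=|z|=1$, and we put $\delta=|z|_D^2$.
For $t>0$ define the renormalised potential $v_t$ by
\begin{equation}
\label{eq:vt}
e^{-v_t(b)}=(2\pi t)^{-n/2}\int e^{-V(\xi)-|\xi-b|^2/2t}\,d\xi,\qquad b\in\R^n.
\end{equation}
It is smooth, and convex by Pr\'ekopa's theorem.
The function $|b|^2/2t-v_t(b)$ is a logarithmic Laplace transform.
Hence $0\leq\He v_t\leq1/t$, and $\He v_1(0)=D$ and $\nabla^3v_1(0)=-\kappa$.

Let $U=v_{1/2}$ and $H=\He U$, so that $0\leq H\leq2$.
We have $e^{-v_1(b)}\propto\int e^{-U(\eta)-|\eta-b|^2}d\eta$.
Let $\E_b$ refer to the probability density proportional to this integrand.
Shifting $\eta$ by $b$ and differentiating twice, we get
\begin{equation}
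\label{eq:two-step}
\partial_z^2v_1(b)=\E_b[z\cdot Hz]-\var_b(\partial_zU).
\end{equation}
Set $g_1=z\cdot Hz\geq0$ and $g_2=(\partial_zU-\E_0\partial_zU)^2$.
At $b=0$ the identity reads $\delta=\E_0g_1-\E_0g_2$.
By the Brascamp--Lieb inequality, and since $\lambda^2/(\lambda+2)\leq\lambda/2$ on $[0,2]$,
\[
\E_0g_2\leq\E_0\big[Hz\cdot(H+2)^{-1}Hz\big]\leq\tfrac12\E_0g_1.
\]
Thus $\E_0g_1\leq2\delta$ and $\E_0g_2\leq\delta$, so that $g=g_1+g_2$ satisfies $\|g\|_{L^1}\leq3\delta$.
We also have $\|g\|_{L^2}\lesssim1$, because $g_1\leq2$ and $\partial_zU$ is $2$-Lipschitz.

We now differentiate \eqref{eq:two-step} in the direction $u$, using $\partial_u\E_b[\,\cdot\,]=2\cov_b(u\cdot\eta,\,\cdot\,)$. This gives
\[
-\kappa(u,z,z)=2\,\E_0\big[u\cdot(\eta-\E_0\eta)\,(g_1-g_2)\big].
\]
Let $p=2/\theta$ and let $p'$ be the conjugate exponent.
The first factor has $L^p$ norm $\lesssim\sqrt p$, and $\|g\|_{L^{p'}}\leq\|g\|_{L^1}^{1-\theta}\|g\|_{L^2}^\theta\lesssim\delta^{1-\theta}$.
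H\"older's inequality completes the proof.
\end{proof}

\begin{lemma}
\label{lem:bochner}
For $z,u,w\in\R^n$,
\begin{equation}
\label{eq:bochner}
|\kappa(z,u,w)|\lesssim|z|_D|u|_C|w|_C.
\end{equation}
\end{lemma}

\begin{proof}
Neither side changes if $\xi$ is replaced by its orthogonal projection onto the span of $z,u,w$.
By Pr\'ekopa's theorem the law of the projection is of the same form, so we may assume $n\leq3$.
Replacing $V$ by the function $v_t$ in \eqref{eq:vt} and letting $t\to0$ at the end, we may also assume that $V$ is smooth.
Indeed, all moments converge by dominated convergence, since $V$ is bounded below by an affine function.

The vector $\eta=C^{-1/2}(\xi-\E\xi)$ is centred and has identity covariance.
Its density $e^{-J}$ satisfies $\He J\geq C$.
Put $\bar z=C^{1/2}z$, $\bar u=C^{1/2}u$, $\bar w=C^{1/2}w$ and $L=-\Delta+\nabla J\cdot\nabla$.
The space $LC_c^\infty$ is dense in the centred functions of $L^2(e^{-J})$.
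To see this, note that a function $g$ orthogonal to it is smooth and solves $Lg=0$.
Then $\E[\chi^2|\nabla g|^2]\leq4\E[g^2|\nabla\chi|^2]$ for every cutoff $\chi$, so $g$ is constant.

Choose $\psi_j\in C_c^\infty$ with $L\psi_j\to\bar z\cdot\eta$ in $L^2$.
Integration by parts gives $\E\nabla\psi_j=\E[\eta L\psi_j]\to\bar z$.
By the Bochner formula and Jensen's inequality,
\[
\E(L\psi_j)^2=\E\|\He\psi_j\|_{\rm HS}^2+\E[\nabla\psi_j\cdot\He J\,\nabla\psi_j]
\geq\E\|\He\psi_j\|_{\rm HS}^2+|\E\nabla\psi_j|_C^2.
\]
Together with the Poincar\'e inequality for $\eta$, this yields
\[
\limsup_{j\to\infty}\E|\nabla\psi_j-\E\nabla\psi_j|^2\lesssim|\bar z|^2-|\bar z|_C^2=z\cdot CDz\leq|z|_D^2.
\]
The function $R(\eta)=(\bar u\cdot\eta)(\bar w\cdot\eta)$ satisfies $\E\nabla R=0$ and $\E|\nabla R|^2\leq4|u|_C^2|w|_C^2$. Hence
\[
\kappa(z,u,w)=\E[(\bar z\cdot\eta)R]=\lim_{j\to\infty}\E\big[(\nabla\psi_j-\E\nabla\psi_j)\cdot\nabla R\big],
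\]
and \eqref{eq:bochner} follows from the Cauchy--Schwarz inequality.
\end{proof}

To combine these bounds, let $v\in\R^n$ and $e=v\cdot CDv$, and write $v=z+w$ with $z=Cv$ and $w=Dv$.
Then $|z|_D^2=v\cdot C^2Dv\leq e$ and $|w|_C^2=v\cdot CD^2v\leq e$.
We apply Lemma \ref{lem:harnack} to $\kappa(u,z,z)$, Lemma \ref{lem:bochner} to $\kappa(u,z,w)$ and \eqref{eq:trivial} to $\kappa(u,w,w)$.
Since $|u|_C\leq|u|$, the result is
\begin{equation}
\label{eq:one-site}
|\kappa(u,v,v)|\lesssim\theta^{-1/2}|u|\big(e+e^{1-\theta}|Cv|^{2\theta}\big),\qquad\theta\in(0,1].
\end{equation}

\subsection{Summation over the lattice}

\begin{proof}[Proof of Proposition \ref{prop:cumulant}]
As $\cE$ is a non-negative quadratic form, polarisation and scaling reduce the claim to $y'=y''$.
Since $\|y\|_q$ decreases in $q$, we may assume $q\geq d/2$.
Let $\theta=d/2q$, $e_x=y_x'\cdot C_x(1-C_x)y_x'$ and $z=Cy'$.
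This choice of $\theta$ ensures that
\[
\frac1q+(1-\theta)+\theta\,\frac{d-2}{d}=1.
\]
By \eqref{eq:one-site} and H\"older's inequality,
\[
|K_1(y,y',y')|\leq\sum_x|\kappa_x(y_x,y_x',y_x')|
\lesssim\sqrt q\,\|y\|_q\Big[\sum_xe_x+\Big(\sum_xe_x\Big)^{1-\theta}\|z\|_{2d/(d-2)}^{2\theta}\Big].
\]
By \eqref{eq:energy} we have $\sum_xe_x\leq\cE(y')$, and by \eqref{eq:lattice} we have $\|z\|_{2d/(d-2)}^2\lesssim\ip z{Qz}\leq\cE(y')$.
\end{proof}

\section{Proof of the main results}

We begin with the normal approximation.
Along the flow, $X$ splits into a continuous martingale and a conditionally independent sum.
We use \eqref{eq:key} to show that the total variance of these two parts is almost deterministic.

\begin{proof}[Proof of Theorem \ref{thm:clt}]
Let $\rho_x=|f_x|_{C_x}$ be the standard deviation of $f_x\cdot\phi_x$ under $\mu_1$.
To prove \eqref{eq:variance-lower}, fix $x$ and let $g=f\mathbf 1_{\{x\}}$.
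We have $A_tg=\E[CY_1^{t,g}\mid\cF_t]$, so \eqref{eq:domination-p} gives $\|(A_tg)_y\|_{L^2}\leq G_t(y,x)\|\rho_x\|_{L^2}$.
By \eqref{eq:dm-dA}, and since $G_tPG_t=-\partial_tG_t$ and $G_1=1$,
\[
\sigma_x^2=\E\rho_x^2+\int_0^1\E\ip{A_tg}{PA_tg}dt
\leq\E\rho_x^2\Big(1+\int_0^1(G_tPG_t)(x,x)dt\Big)=G(x,x)\,\E\rho_x^2.
\]
Again by \eqref{eq:dm-dA}, we have $\sum_x\E\rho_x^2=\E A_1(f,f)\leq\sigma^2$.
Since $G(x,x)\lesssim1$, this proves \eqref{eq:variance-lower}.

For \eqref{eq:wasserstein} we may assume $\sigma=1$ and $\sigma_*\leq1$. Define
\[
M_t=\ip f{m_t-m_0},\qquad S_t=A_t(f,f),\qquad N_t=[M]_t+S_t,
\]
where $[M]$ is the quadratic variation.
A variance under $\mu_t$ is at most the second moment about the mean under $\mu$.
Using $\E\mu_t=\mu$, Jensen's inequality, log-concavity and \eqref{eq:variance-lower}, we thus get
\begin{equation}
\label{eq:fourth}
\E S_t^2\lesssim1,\qquad\sum_x\E\rho_x^4\lesssim\sum_x\sigma_x^4\lesssim\sigma_*^2.
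\end{equation}
By \eqref{eq:dm-dA} we have $N_0=1$ and $dN_t=K_t(P^{1/2}dW_t,f,f)$. As $P\leq1$,
\begin{equation}
\label{eq:var-N}
\E(N_1-1)^2\leq\int_0^1\E\|K_t(\cdot,f,f)\|_2^2\,dt.
\end{equation}
We bound the integrand in two ways.
First, \eqref{eq:key} with $q=12$ and \eqref{eq:resolvent} give $\|K_t(\cdot,f,f)\|_2\lesssim t^{-3/8}S_t$, so the integrand is $\lesssim t^{-3/4}$.
Second, by Lemma \ref{lem:martingales}, \eqref{eq:trivial} and Proposition \ref{prop:domination}, we have for every $g$
\[
|K_t(g,f,f)|\lesssim\E\Big[\sum_x(G_t|g|)_x|Y_1^{t,f}(x)|_{C_x}^2\Bigm|\cF_t\Big]
\leq\frac{\|g\|_2}{t}\,\E\Big[\sum_x|Y_1^{t,f}(x)|_{C_x}^4\Bigm|\cF_t\Big]^{1/2}.
\]
By \eqref{eq:domination-p} with $p=4$, \eqref{eq:resolvent} and \eqref{eq:fourth}, the integrand in \eqref{eq:var-N} is therefore also $\lesssim t^{-6}\sigma_*^2$.
Splitting the integral at $t=\sigma_*^{8/21}$, we conclude that
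\begin{equation}
\label{eq:N-concentration}
\E(N_1-1)^2\lesssim\sigma_*^{2/21}.
\end{equation}

Let $B$ be an independent real Brownian motion.
Continue $M$ by $dM_t=S_1^{1/2}dB_t$ on $[1,2]$ and by $dM_t=dB_t$ afterwards, so that $[M]_2=N_1$.
Let $T\leq3$ be the first time at which $[M]$ equals $1$.
By the Dambis--Dubins--Schwarz theorem $M_T$ is standard normal, and $\E(M_2-M_T)^2=\E|N_1-1|$.
By \eqref{eq:N-concentration},
\begin{equation}
\label{eq:first-half}
\cW_1(M_2,\cN(0,1))\lesssim\sigma_*^{1/42}.
\end{equation}
Finally, sample $\phi$ from $\mu_1$ given $\cF_1$, so that its unconditional law is $\mu$.
Given $\cF_1$, the variable $X-\E X-M_1$ is a sum of independent centred log-concave variables with variances $\rho_x^2$, while $M_2-M_1$ is centred normal with variance $S_1=\sum_x\rho_x^2$.
For a sum of independent centred variables, the $\cW_1$ distance to the normal law of the same variance is at most the sum of the third absolute moments divided by the variance \cite{Gol10}.
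Hence, by \eqref{eq:fourth},
\[
\cW_1(X-\E X,M_2)\lesssim\E\Big[\frac{\sum_x\rho_x^3}{\sum_x\rho_x^2}\Big]
\leq\E\max_x\rho_x\leq\Big(\sum_x\E\rho_x^4\Big)^{1/4}\lesssim\sigma_*^{1/2}.
\]
Together with \eqref{eq:first-half}, this proves \eqref{eq:wasserstein}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:triviality}]
By linearity in $F$ it suffices to show that the limit of $\Phi_\epsilon(F)$ is Gaussian for each $F$.
We use Theorem \ref{thm:clt} with $f_x=T_\epsilon^\top F(\epsilon x)$.
The variables $\Phi_\epsilon(F)$ are log-concave and tight, so their variances $\sigma^2$ are bounded.
Since a limit of Gaussian laws is Gaussian, it remains to check that $\sigma_*\to0$.

If $T_\epsilon\to0$, this follows from the bound $\sigma_x\lesssim|f_x|$, which holds by \eqref{eq:BL}.
If $\mu_\epsilon$ is translation invariant, then $\sigma_x^2=F(\epsilon x)\cdot\Gamma_\epsilon F(\epsilon x)$ with $\Gamma_\epsilon=T_\epsilon\cov(\phi_0)T_\epsilon^\top\geq0$.
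The matrices $J_\epsilon=\epsilon^d\sum_xF(\epsilon x)F(\epsilon x)^\top$ converge to $\int FF^\top$, which is positive definite on the span of the values of $F$.
Thus $F(y)F(y)^\top\lesssim_FJ_\epsilon$ for all $y\in\R^d$ and all small $\epsilon$.
Taking the trace against $\Gamma_\epsilon$ and using \eqref{eq:variance-lower}, we get $\sigma_*^2\lesssim_F\epsilon^d\sum_x\sigma_x^2\lesssim\epsilon^d\sigma^2$.
\end{proof}

For the rest of this section we use the canonical normalisation, and we set $f_x=(4d)^{-1/2}\epsilon^{(d+2)/2}F(\epsilon x)$.
By \eqref{eq:lattice} we have $(G|f|)_x\lesssim_F\epsilon^{(d-2)/2}(1+\epsilon|x|)^{2-d}$. Hence, uniformly in $q\geq12$,
\begin{equation}
\label{eq:canonical}
\ip f{Gf}\lesssim_F1,\qquad\big\|G|f|\big\|_q\lesssim_F\epsilon^{(d-2)/2-d/q}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:free}(i)]
Let $\Psi(\tau)=\log\E e^{\tau\Phi_\epsilon(F)}$.
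Tilting $\mu$ by $e^{\tau\ip f\phi}$ gives another measure of the form \eqref{eq:model}.
For this measure, \eqref{eq:key} at $s=0$ and \eqref{eq:BL} show that
\[
|\Psi'''(\tau)|\lesssim\sqrt q\,\big\|G|f|\big\|_q\ip f{Gf}.
\]
We choose $q=12+\log(1/\epsilon)$ in \eqref{eq:canonical} and apply Taylor's formula.
\end{proof}

It remains to identify the covariance.
Let $z=A_0f$ be the linear response to $f$.
For a quadratic potential with mass matrix $\sM$ we would have $f-Qz=\sM z$, and so $z\cdot(f-Qz)\geq0$ at every site.
The next result shows that this positivity holds approximately for all convex potentials.

\begin{proposition}
\label{prop:positivity}
Let $\chi\in C_c^\infty(\R^d)$ be non-negative and write $\chi_x=\chi(\epsilon x)$.
Let $\epsilon\leq1/2$, and assume that $\Lambda$ contains a sufficiently large box, depending on $\epsilon$, $F$ and $\chi$. Then $z=A_0f$ satisfies
\begin{equation}
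\label{eq:positivity}
\ip{\chi z}{f-Qz}\geq-c\,\epsilon^{1/(2d)},
\end{equation}
where $c$ depends only on $d$, $n$, $F$ and $\chi$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $n$, $F$ and $\chi$.
Let $Y=Y^{0,f}$, so that $\E Z_t=z$, and put $\zeta_t=Z_t-z$.
At every site $Z_1\cdot(Y_1-Z_1)=Y_1\cdot C(1-C)Y_1\geq0$.
Using \eqref{eq:Y-integral}, the martingale property of $Z$ and $P=1-Q$, we get
\begin{align*}
0\leq\E\ip{\chi Z_1}{Y_1-Z_1}
&=\ip{\chi z}f+\int_0^1\E\ip{\chi Z_t}{PZ_t}dt-\E\ip{\chi Z_1}{Z_1}\\
&\leq\ip{\chi z}f-\int_0^1\E\ip{\chi Z_t}{QZ_t}dt
=\ip{\chi z}{f-Qz}-\int_0^1\E\ip{\chi\zeta_t}{Q\zeta_t}dt.
\end{align*}
We have $\zeta_t\cdot Q\zeta_t\geq\frac12Q|\zeta_t|^2$ at every site, and hence $\ip{\chi\zeta_t}{Q\zeta_t}\geq\frac12\ip{Q\chi}{|\zeta_t|^2}$.
The function $Q\chi$ is $O(\epsilon^2)$ and is supported in a box $\Omega$ of side $O(1/\epsilon)$.
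Since $\E|\zeta_t(x)|^2$ increases in $t$, it is enough to prove
\begin{equation}
\label{eq:goal}
\epsilon^2\sum_{x\in\Omega}\E|\zeta_1(x)|^2\lesssim\epsilon^{1/(2d)}.
\end{equation}

Let $\delta=\epsilon^{1/(4d)}$, and cover $\Omega$ by $O(\delta^{-d})$ disjoint cubes $R\subset\Lambda$ of side $\ell=\lceil\delta/\epsilon\rceil$.
Write $\bar\zeta_R$ for the average of $\zeta_1$ over $R$. The Poincar\'e inequality on cubes gives
\begin{equation}
\label{eq:cubes}
\sum_{x\in\Omega}|\zeta_1(x)|^2\lesssim\ell^2\ip{\zeta_1}{Q\zeta_1}+\ell^d\sum_R|\bar\zeta_R|^2.
\end{equation}
For the first term, Proposition \ref{prop:energy}, \eqref{eq:BL} and \eqref{eq:canonical} give
\begin{equation}
\label{eq:gradient}
\E\ip{\zeta_1}{Q\zeta_1}\leq\E\ip{Z_1}{QZ_1}\leq\E\cE(Y_1)\leq\ip f{Gf}\lesssim1.
\end{equation}
For the second term, let $g=\ell^{-d}\mathbf 1_Re$ with a unit vector $e\in\R^n$.
Then $A_t(g,g)\leq\ip g{Gg}\lesssim\ell^{2-d}$.
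For any $g'$ we have $K_t(g',Y_t,g)=\E[K_1(Y_1^{t,g'},Y_1,Y_1^{t,g})\mid\cF_t]$.
We apply Proposition \ref{prop:cumulant} with $q=12$, taking the $\ell^{12}$ norm once of $Y_1$ and once of $Y_1^{t,g'}$.
By Propositions \ref{prop:domination} and \ref{prop:energy} this gives the two bounds
\begin{align*}
|K_t(g',Y_t,g)|&\lesssim\big\|G|f|\big\|_{12}\,A_t(g',g')^{1/2}\,\ell^{1-d/2}
\lesssim\epsilon^{1/4}t^{-1/2}\ell^{1-d/2}\|g'\|_2,\\
|K_t(g',Y_t,g)|&\lesssim t^{-3/8}\,\E[\cE(Y_1)\mid\cF_t]^{1/2}\,\ell^{1-d/2}\|g'\|_2,
\end{align*}
where we used \eqref{eq:resolvent}, \eqref{eq:BL}, \eqref{eq:canonical} and $(d-2)/2-d/12\geq1/4$.
Multiplying the resulting bounds on $\|K_t(\cdot,Y_t,g)\|_2$ and using \eqref{eq:dZ} and \eqref{eq:gradient}, we find
\[
\E\ip{\zeta_1}g^2\leq\int_0^1\E\|K_t(\cdot,Y_t,g)\|_2^2\,dt
\lesssim\epsilon^{1/4}\ell^{2-d}\int_0^1t^{-7/8}dt.
\]
Thus $\E|\bar\zeta_R|^2\lesssim\epsilon^{1/4}\ell^{2-d}$.
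By \eqref{eq:cubes}, the left hand side of \eqref{eq:goal} is $\lesssim\delta^2(1+\delta^{-d}\epsilon^{1/4})=2\epsilon^{1/(2d)}$.
\end{proof}

In the continuum, local positivity characterises the free covariances.
The following statement is deterministic and is proved in Appendix \ref{app:free}.

\begin{lemma}
\label{lem:free}
Let $\Sigma$ be a measurable function from $\R^d$ to the Hermitian $n\times n$ matrices with $0\leq\Sigma(p)\leq|p|^{-2}$.
Assume that for every $F\in C_c^\infty(\R^d,\R^n)$ the smooth function $u_F$ with Fourier transform $\Sigma\hat F$ is real and satisfies
\begin{equation}
\label{eq:pointwise}
u_F(0)\cdot(F+\Delta u_F)(0)\geq0.
\end{equation}
Then $\Sigma(p)=(|p|^2+\sM)^{-1}\Pi$ for a.e.\ $p$, with $\sM$ and $\Pi$ as in \eqref{eq:free-covariance}.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:free}(ii)]
By \eqref{eq:BL}, the covariance of $\mu_\epsilon$ is bounded as a form by the inverse of $Q$ on $\Z^d$.
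Being translation invariant, it is therefore a Fourier multiplier.
We write its symbol at the momentum $\epsilon p$ as $4d\,\epsilon^{-2}\Sigma_\epsilon(p)$, for $p\in B_\epsilon=[-\pi/\epsilon,\pi/\epsilon]^d$, and set $\Sigma_\epsilon=0$ outside $B_\epsilon$. On $B_\epsilon$,
\[
0\leq\Sigma_\epsilon(p)\leq\Big(\epsilon^{-2}\sum_{i=1}^d2(1-\cos\epsilon p_i)\Big)^{-1}\lesssim|p|^{-2}.
\]
Along a subsequence, $|p|^2\Sigma_\epsilon$ converges weak-$*$ in $L^\infty$ to a function $|p|^2\Sigma$ with $0\leq\Sigma\leq|p|^{-2}$.

Let $\hat F_\epsilon(p)=\epsilon^d\sum_xF(\epsilon x)e^{-i\epsilon p\cdot x}$.
The response $z_x=\cov(\phi_x,\Phi_\epsilon(F))$ is given by
\[
z_x=(4d)^{1/2}\epsilon^{(d-2)/2}u_\epsilon(\epsilon x),\qquad
u_\epsilon(y)=(2\pi)^{-d}\int_{B_\epsilon}e^{ip\cdot y}\Sigma_\epsilon(p)\hat F_\epsilon(p)\,dp.
\]
We have $\hat F_\epsilon\to\hat F$ pointwise, and summation by parts gives $|\hat F_\epsilon(p)|\lesssim_{F,k}(1+|p|)^{-k}$ on $B_\epsilon$ for every $k$.
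Since $|p|^{-2}$ is locally integrable, it follows that $u_\epsilon$ and all its derivatives converge boundedly, and hence locally uniformly, to $u_F$ and its derivatives.
In particular $u_F$ is real and
\begin{equation}
\label{eq:variance-limit}
\var\Phi_\epsilon(F)=\epsilon^d\sum_xF(\epsilon x)\cdot u_\epsilon(\epsilon x)\to\int F\cdot u_F.
\end{equation}
The inequality \eqref{eq:positivity} involves only finitely many covariances, so it holds for convex states.
Its left hand side converges to $\int\chi\,u_F\cdot(F+\Delta u_F)$, which is thus non-negative for every $\chi\geq0$.
This gives \eqref{eq:pointwise}, and Lemma \ref{lem:free} identifies $\Sigma$.
By \eqref{eq:rate} and \eqref{eq:variance-limit}, $\Phi_\epsilon$ converges along the subsequence to the centred Gaussian field with covariance \eqref{eq:free-covariance}.
\end{proof}

\appendix
\section{A characterisation of the free covariance}
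\label{app:free}

\begin{proof}[Proof of Lemma \ref{lem:free}]
Consider the linear subspace
\[
\cR=\big\{\big(u_F(0),(F+\Delta u_F)(0)\big)\colon F\in C_c^\infty(\R^d,\R^n)\big\}\subseteq\R^n\times\R^n.
\]
By \eqref{eq:pointwise} we have $u\cdot w\geq0$ for $(u,w)\in\cR$.
Hence $\cR$ meets the subspace $\{(u,-u)\}$ only at $0$, and $\dim\cR\leq n$.
If $(\alpha,\beta)\in\cR^\perp$, then
\[
\int\big[\alpha^\top\Sigma(p)+\beta^\top(1-|p|^2\Sigma(p))\big]\hat F(p)\,dp=0
\]
for all real, and hence for all complex, test functions $F$.
The bracket defines a tempered distribution, so it vanishes a.e.
We apply this to a basis of $\cR^\perp$.
It follows that for a.e.\ $p$ the injective linear map
\[
\mathbb C^n\ni e\mapsto\big(\Sigma(p)e,\ e-|p|^2\Sigma(p)e\big)
\]
takes values in the complexification of $\cR$.
Therefore $\dim\cR=n$ and the map is onto. This means that, for a.e.\ $p$,
\begin{equation}
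\label{eq:relation}
\Sigma(p)\big(w+|p|^2u\big)=u\qquad\text{for all }(u,w)\in\cR.
\end{equation}
Since $\Sigma(p)$ is Hermitian, \eqref{eq:relation} implies $u\cdot w'=w\cdot u'$ for all $(u,w),(u',w')\in\cR$.

Let $E$ be the projection of $\cR$ onto the first factor.
The space $\{w\colon(0,w)\in\cR\}$ is orthogonal to $E$ and has dimension $n-\dim E$, so it equals $E^\perp$.
Consequently
\[
\cR=\{(u,\sM u+w)\colon u\in E,\ w\in E^\perp\}
\]
for a linear map $\sM$ on $E$, which is symmetric and non-negative by the above.
Now \eqref{eq:relation} states that $\Sigma(p)=(|p|^2+\sM)^{-1}\Pi$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Aiz82} M.~Aizenman. Geometric analysis of $\phi^4$ fields and Ising models. I, II. \emph{Comm. Math. Phys.} 86 (1982).
\bibitem{ADC21} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.} 194 (2021).
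\bibitem{AGH79} S.~Albeverio, G.~Gallavotti and R.~H\o egh-Krohn. Some results for the exponential interaction in two or more dimensions. \emph{Comm. Math. Phys.} 70 (1979).
\bibitem{BGL14} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.
\bibitem{BK20} F.~Barthe and B.~Klartag. Spectral gaps, symmetries and log-concave perturbations. \emph{Bull. Hellenic Math. Soc.} 64 (2020).
\bibitem{BB19} R.~Bauerschmidt and T.~Bodineau. A very simple proof of the LSI for high temperature spin systems. \emph{J. Funct. Anal.} 276 (2019).
\bibitem{BBD24} R.~Bauerschmidt, T.~Bodineau and B.~Dagallier. Stochastic dynamics and the Polchinski equation: an introduction. \emph{Probab. Surv.} 21 (2024).
\bibitem{BL76} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22 (1976).
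\bibitem{BFS83} D.~Brydges, J.~Fr\"ohlich and A.~Sokal. A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories. \emph{Comm. Math. Phys.} 91 (1983).
\bibitem{BCS26} S.~Buchholz, C.~Cotar and F.~Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian free field. arXiv:2608.14526.
\bibitem{CE22} Y.~Chen and R.~Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. \emph{Proc. FOCS} (2022).
\bibitem{CS14} J.~G. Conlon and T.~Spencer. A strong central limit theorem for a class of random surfaces. \emph{Comm. Math. Phys.} 325 (2014).
\bibitem{CF20} T.~A. Courtade and M.~Fathi. Stability of the Bakry--\'Emery theorem on $\R^n$. \emph{J. Funct. Anal.} 279 (2020).
\bibitem{Dyb25} W.~Dybalski. Exact Schwinger functions for a class of bounded interactions in $d\geq2$. arXiv:2502.07546.
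\bibitem{Eld13} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem{EMZ20} R.~Eldan, D.~Mikulincer and A.~Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Ann. Probab.} 48 (2020).
\bibitem{Fro82} J.~Fr\"ohlich. On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\geq4$ dimensions. \emph{Nuclear Phys. B} 200 (1982).
\bibitem{Gol10} L.~Goldstein. Bounds on the constant in the mean central limit theorem. \emph{Ann. Probab.} 38 (2010).
\bibitem{HH96} K.~Halpern and K.~Huang. Nontrivial directions for scalar fields. \emph{Phys. Rev. D} 53 (1996). arXiv:hep-th/9510240.
\bibitem{HS94} B.~Helffer and J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74 (1994).
\bibitem{HK71} R.~H\o egh-Krohn. A general class of quantum fields without cut-offs in two space-time dimensions. \emph{Comm. Math. Phys.} 21 (1971).
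\bibitem{Hof25} M.~Hofstetter. A coupling for the Liouville and the sinh-Gordon model in the $L^2$ phase. arXiv preprint, 2025.
\bibitem{KLS95} R.~Kannan, L.~Lov\'asz and M.~Simonovits. Isoperimetric problems for convex bodies and a localization lemma. \emph{Discrete Comput. Geom.} 13 (1995).
\bibitem{Kla23} B.~Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. \emph{Ars Inven. Anal.} (2023).
\bibitem{LV07} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30 (2007).
\bibitem{MS24} D.~Mikulincer and Y.~Shenfeld. The Brownian transport map. \emph{Probab. Theory Related Fields} 190 (2024).
\bibitem{Mor96} T.~R. Morris. Comment on ``Fixed-point structure of scalar fields''. \emph{Phys. Rev. Lett.} 77 (1996).
\bibitem{NS97} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183 (1997).
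\bibitem{New80} C.~M. Newman. Normal fluctuations and the FKG inequalities. \emph{Comm. Math. Phys.} 74 (1980).
\bibitem{Pan23} R.~Panis. Triviality of the scaling limits of critical Ising and $\varphi^4$ models with effective dimension at least four. arXiv:2309.05797.
\bibitem{Woe00} W.~Woess. \emph{Random walks on infinite graphs and groups}. Cambridge University Press, 2000.
\end{thebibliography}

\end{document}
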